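\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[Discontinuous solutions of the $p$-Laplace system]{Discontinuous solutions of the superquadratic\\ $p$-Laplace system with a measurable coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the system $\Div(a(x)|Du|^{p-2}Du)=0$, where $p>2$ and the scalar coefficient $a$ is measurable and lies between two positive constants. Its solutions are locally bounded, and they are H\"older continuous if there is only one equation or if $p\ge n$. We prove that in general they are not continuous: for $4+\frac{4}{n-3}<p<n$ there is a bounded solution $u:\R^n\to\R^2$ with a discontinuity at the origin. Consequently, for $p>\frac{16}{3}$, the theorem of De Giorgi holds for this system if and only if $p\ge n$. The construction makes $|Du|$ small along a sequence of finely folded hypersurfaces, which act as insulating walls. In the last section we obtain singular planes of the largest possible dimension, we treat nondegenerate integrands, and we give discontinuous minimizers of anisotropic integrals for every $p>2$ in high dimension.
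\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the continuity of solutions to the system
\begin{equation}\label{system}
\sum_{i=1}^n\frac{\partial}{\partial x_i}\Big(a(x)\,|Du|^{p-2}D_iu^\alpha\Big)=0,\qquad 1\le\alpha\le m.
\end{equation}
Here $u=(u^1,\dots,u^m)$ is defined in an open set $\Omega\subset\R^n$, $|Du|$ is the Euclidean norm of the matrix $Du$, and $p>2$. The scalar function $a$ is measurable and, for some constant $L$,
\begin{equation}\label{coeff}
1\le a(x)\le L.
\end{equation}
A weak solution is a map $u\in W^{1,p}_{\rm loc}(\Omega;\R^m)$ such that
\[
\int_\Omega a(x)|Du|^{p-2}Du^\alpha\cdot D\varphi\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega),\ 1\le\alpha\le m.
\]
By convexity, the weak solutions are exactly the local minimizers of $\int a(x)|Du|^p\,dx$.

Our main result says that the theorem of De Giorgi does not extend to \eqref{system}.

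\begin{theorem}\label{t:main}
Let $n\ge6$ and
\begin{equation}\label{range}
4+\frac{4}{n-3}<p<n.
\end{equation}
There exist $L,\Lambda>1$, a measurable function $a:\R^n\to[1,L]$ and a bounded weak solution $u\in W^{1,p}_{\rm loc}(\R^n;\R^2)$ of \eqref{system} with the following properties: $u$ is locally Lipschitz in $\R^n\setminus\{0\}$, it maps the unit sphere onto the closed unit disc, and
\[
u(\Lambda x)=u(x)\qquad\text{for all }x\neq0.
\]
In particular, no representative of $u$ is continuous at the origin.
\end{theorem}

The solution is entire, bounded and not constant, so the Liouville theorem fails as well. Adding zero components, we get an example for every $m\ge2$.

For a single equation, bounded measurable coefficients are enough for H\"older continuity, by De Giorgi \cite{DG57} and Ladyzhenskaya and Ural'tseva \cite{LU}. Solutions of general systems may be discontinuous or unbounded, see \cite{DG68}, \cite{GM}, \cite{SY} and the survey \cite{Min}. One therefore looks for structure conditions on a system $\Div A^\alpha(x,Du)=0$ under which the scalar theory survives. Two such conditions are known to give local boundedness. The first, due to Meier \cite{Meier}, is a sign condition on the indicator function:
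\begin{equation}\label{meier}
\sum_{\alpha,\beta,i}A_i^\alpha(x,z)\,z_i^\beta\,\frac{u^\alpha u^\beta}{|u|^2}\ge0.
\end{equation}
The second is componentwise coercivity, which in its simplest form reads
\begin{equation}\label{cc}
\sum_{i=1}^nA_i^\alpha(x,z)\,z_i^\alpha\ge\nu|z^\alpha|^p\qquad\text{for every }\alpha,\ \text{with }\nu>0.
\end{equation}
Under \eqref{cc}, boundedness was proved by Bj\"orn \cite{Bj} for $p\le2$. Cupini, Leonetti and Mascolo \cite{CLM} reached a range of larger exponents, and $p,q$-growth, by running De Giorgi's iteration on one component at a time. These results recover the first half of the scalar theory, and they lead to the question whether the second half, the decay of the oscillation, can be recovered too.

System \eqref{system} is the natural test for this question. It satisfies \eqref{meier}, and it satisfies \eqref{cc} in every orthonormal basis of $\R^m$. It comes from a convex integrand that depends on $Du$ only through $|Du|$. For $p=2$ it splits into scalar equations. For constant $a$ its solutions are of class $C^{1,\gamma}$ by Uhlenbeck \cite{Uh}. For autonomous integrands $F(|Du|)$, a vectorial De Giorgi method giving boundedness was developed in \cite{BDNS}, and Ok \cite{Ok} has recently proved H\"older continuity under convexity and growth assumptions alone. To our knowledge, no discontinuous solution of \eqref{system}--\eqref{coeff} was known for any $p>2$. Theorem \ref{t:main} shows that all these structure conditions together do not give continuity.

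The phenomenon is not caused by the degeneracy at $Du=0$. In the range \eqref{range} it also occurs for
\begin{equation}\label{nondeg}
\int a(x)\,(1+|Du|^2)^{p/2}\,dx,
\end{equation}
see Corollary \ref{c:nondeg}. Another model that satisfies both \eqref{meier} and \eqref{cc} is the anisotropic integral
\begin{equation}\label{aniso}
\int\sum_{i=1}^n|Du\;e_i(x)|^p\,dx,
\end{equation}
where the matrix with columns $e_1(x),\dots,e_n(x)$ is measurable and bounded, with bounded inverse. For \eqref{aniso} we find discontinuous minimizers whenever $n\ge5$ and $2+\frac2{n-3}<p<n$, see Corollary \ref{c:aniso}. This covers every $p>2$ if the dimension is large.

We now explain the idea of the construction. We look for a solution $u=(1-v)e^{i\theta}$, where $v\ge0$ vanishes on the cone over a closed curve $\Gamma\subset\Sn$. The function $v$ is a supersolution of a linear equation with conductivity $a|Du|^{p-2}$, so we must defeat the strong maximum principle for that equation. For degenerate linear equations, conducting channels enclosed in insulating layers are known to produce irregular solutions, see for instance \cite{AAKT}. In our case the conductivity cannot be prescribed, because it is generated by the solution. We control it through the angle $\theta$: if the lines along which $\theta$ increases are folded, they become long and $|D\theta|$ becomes small, as in Whitney's example \cite{Wh}. Folding a wall of thickness $\delta$ can reduce $|D\theta|$ by a factor $\delta^\beta$, with $\beta<1$ close to $1$, but it multiplies the area of the wall by $\delta^{-\beta}$. The conductance across the wall is then of order
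\[
\delta^{\beta(p-2)}\,\delta^{-\beta}\,\delta^{-1}=\delta^{\beta(p-3)-1},
\]
and this is small if $p>4$. We surround $\Gamma$ by infinitely many such walls.

The folding maps are variants of the snowflake maps built from straight and bent blocks by Wu \cite{Wu} and by Romney and Vellis \cite{RV} in their work on Grushin spaces. They first lead to a system with a matrix coefficient, which we then replace by a scalar one. That fine scalar mixtures imitate matrices goes back to Marino and Spagnolo \cite{MS}. We need an exact version with pointwise bounds on the gradient, and we obtain it by convex integration, in the spirit of \cite{Kir} and \cite{AFS}.

Let us comment on the range \eqref{range}. Solutions are continuous for $p>n$ by the Sobolev embedding, and for $p=n$ by the higher integrability of the gradient, see \cite[Chapter 6]{Giusti}. On the other hand, $\frac{16}3<p<n$ implies $n\ge6$ and \eqref{range}. For these exponents the answer is therefore complete.

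\begin{corollary}
Let $p>\frac{16}{3}$ and $n,m\ge2$. All weak solutions of all systems \eqref{system}--\eqref{coeff} are continuous if and only if $p\ge n$.
\end{corollary}

Every $p>4$ satisfies \eqref{range} when $n$ is large. For system \eqref{system} we do not decide the question for the exponents $p\in(2,n)$ outside \eqref{range}.

Theorem \ref{t:main} is proved in Section \ref{s:proof}. Section \ref{s:examples} contains examples with larger singular sets and the examples for \eqref{nondeg} and \eqref{aniso}.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We identify $\R^2$ with $\mathbb C$ and set
\[
d:=n-2,\qquad\kappa:=n-p>0.
\]
We write $f\lesssim g$ if $f\le Cg$, where $C$ depends only on $n$, $p$ and on parameters that are fixed in terms of them. We write $f\simeq g$ if $f\lesssim g\lesssim f$. The same notation is used for quadratic forms. The pull-back of the Euclidean metric by a map $\Phi$ is denoted by $|d\Phi|^2$. A map is \emph{almost smooth} if it is smooth on an open set of full measure.

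\subsection*{STEP 1. Folding the sphere}

We begin with a cylinder.

\begin{lemma}\label{l:tube}
Let $k=1$ or $k\ge3$, and let $Z=\{(s,\zeta)\in\R\times\R^k:|\zeta|\le1\}$. There are exponents $\sigma\in(0,k)$, arbitrarily close to $k$, with the following property. For every $\delta\in[0,1]$ there is an almost smooth homeomorphism $\Phi_\delta$ of $Z$ onto itself such that:
\begin{itemize}
\item[(i)] $\Phi_\delta$ commutes with $(s,\zeta)\mapsto(s+1,\zeta)$, and it is the identity where $|\zeta|=1$ or $s\in\mathbb Z$;
\item[(ii)] $\Phi_\delta^{-1}$ is Lipschitz, $\Phi_\delta$ is locally Lipschitz where $\max\{|\zeta|,\delta\}>0$, and
\begin{equation}\label{e:tube}
|d\Phi_\delta|^2\simeq\max\{|\zeta|,\delta\}^{-2\sigma}ds^2+|d\zeta|^2\quad\text{a.e.},
\end{equation}
with constants independent of $\delta$;
\item[(iii)] $\Phi_0(\R\times\{0\})$ has measure zero.
\end{itemize}
\end{lemma}

\begin{proof}
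\emph{Blocks and chains.} Let $\mathcal C=Z\cap\{0\le s\le1\}$ and $\mathcal Q=[0,1]\times[-\frac12,\frac12]^k$. For a small fixed $\rho$ we define two smooth embeddings $P_1,P_2:\mathcal C\to\mathcal Q$, called blocks. The straight block is $P_1(s,\zeta)=(s,\rho\zeta)$. For the bent block, take the broken line that joins the centres of the faces $\{x_1=0\}$ and $\{x_2=\frac12\}$ through the centre of $\mathcal Q$, and round off its corner. Let $P_2$ parametrize the tube of radius $\rho$ about this arc, in such a way that $P_2=P_1$ near $s=0$ and $P_2$ is $P_1$ followed by a rotation of $\mathcal Q$ near $s=1$. Each block meets $\partial\mathcal Q$ only in its two end discs.

Divide $\mathcal Q$ into $K^{k+1}$ equal cubes, with $K$ odd and large. A chain is a sequence of distinct small cubes in which consecutive cubes share a face. For $a=1,2$ there is a chain of exactly $K$ cubes that follows the axis of $P_a(\mathcal C)$ from end to end, at distance $O(1/K)$; for $a=2$ it is a monotone staircase. The interiors of the two blocks contain a common cube of fixed size, centred on their common initial axis. Inside it, we replace both chains by the same serpentine, which visits a fixed proportion of the small cubes. We obtain two chains with the same number $M$ of cubes, where $cK^{k+1}\le M<K^{k+1}$ and $c>0$ does not depend on $K$. Define $\sigma$ by
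\[
M=K^{1+\sigma}.
\]
Then $\sigma<k$, and $\sigma\to k$ as $K\to\infty$. From now on $K$ is fixed.

\emph{One generation.} In each cube of the chain in $P_a(\mathcal C)$, place a copy of a block, scaled by $1/K$, that joins the face of entry to the face of exit. Parametrize the $l$-th copy over $l/M\le s\le(l+1)/M$. After constant orthogonal changes of $\zeta$, these parametrizations fit together into a smooth embedding $\iota_1:\mathcal C\to P_a(\mathcal C)$. We compare it with $\iota_0(s,\zeta)=P_a(\phi(s),\zeta/K)$, where $\phi$ is an increasing diffeomorphism of $[0,1]$ with slope $M/K$ near $0$ and $1$.

Both embeddings are closed tubular neighbourhoods of arcs in the cell $P_a(\mathcal C)$, and near each end they agree up to an orthogonal change of $\zeta$. The two arcs are isotopic relative to their ends. This follows from the Schoenflies theorem if $k+1=2$, and from general position if $k+1\ge4$. We now use the isotopy extension theorem, and the uniqueness of closed tubular neighbourhoods up to isotopy and orthogonal bundle maps \cite[Chapters 4 and 8]{Hirsch}. They give a diffeomorphism $\Theta$ of $P_a(\mathcal C)$, equal to the identity on the boundary, and a smooth path $O(s)$ of orthogonal matrices, such that $\Theta(\iota_0(s,\zeta))=\iota_1(s,O(s)\zeta)$.

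Take a smooth function $0\le\eta(\zeta)\le1$, equal to $1$ for $|\zeta|\le1/K$ and to $0$ for $|\zeta|=1$, and put
\[
G_a(s,\zeta)=\Theta\circ P_a\big(s+\eta(\zeta)(\phi(s)-s),\zeta\big).
\]
This is a diffeomorphism of $\mathcal C$ onto $P_a(\mathcal C)$, and $G_a=P_a$ on $\partial\mathcal C$. For $(s,\zeta)\in\mathcal C$ and $0\le l<M$ we have
\begin{equation}\label{e:gen}
G_a\Big(\frac{l+s}{M},\frac{\zeta}{K}\Big)=\mathcal I\Big(\frac1K\,P_b\big(s,O(s)\zeta\big)\Big),
\end{equation}
where the isometry $\mathcal I$, the index $b\in\{1,2\}$ and the smooth orthogonal path $O$ now depend on $a$ and $l$.

\emph{Iteration.} Let $F_a^0=P_a$. Let $F_a^{i+1}$ be equal to $G_a$ for $|\zeta|\ge1/K$, and let it be given for $|\zeta|\le1/K$ by \eqref{e:gen} with $F_b^i$ in place of $P_b$. By induction, $F_a^i$ is an almost smooth bi-Lipschitz map of $\mathcal C$ onto $P_a(\mathcal C)$ that equals $P_a$ on $\partial\mathcal C$. For $j<i$, $0\le l<M^j$ and $1/K\le|\zeta|\le1$ it has the form
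\[
F_a^i\Big(\frac{l+s}{M^j},\frac{\zeta}{K^j}\Big)=\mathcal I\Big(\frac1{K^j}\,G_b\big(s,O(s)\zeta\big)\Big).
\]
For $j=i$ the same holds for all $|\zeta|\le1$, with $P_b$ in place of $G_b$. Here $O$ is a product of $j$ of the finitely many paths in \eqref{e:gen}, run at the speeds $1,M^{-1},\dots,M^{1-j}$. Hence $|O'|$ is bounded independently of $i,j,l$. In the original variables, on each of these pieces,
\[
|dF_a^i|^2\simeq K^{-2j}\big(M^{2j}ds^2+K^{2j}|d\zeta|^2\big)=K^{2j\sigma}ds^2+|d\zeta|^2.
\]

For $K^{-i-1}<\delta\le K^{-i}$, let $\Phi_\delta$ be the periodic extension of $P_1^{-1}\circ F_1^i$. It satisfies (i) and (ii). Since $Z$ is convex, the maps $\Phi_\delta^{-1}$ are Lipschitz uniformly in $\delta$. For $i'>i$ we have $F_1^{i'}=F_1^i$ where $|\zeta|\ge K^{-i}$, and $|F_1^{i'}-F_1^i|\lesssim K^{-i}$ everywhere. Thus $\Phi_\delta$ converges uniformly, as $\delta\to0$, to a homeomorphism $\Phi_0$ that satisfies (i) and (ii). Finally, for every $i$, the set $P_1\circ\Phi_0([0,1]\times\{0\})$ is covered by $M^i$ cubes of side $K^{-i}$. Since $M<K^{k+1}$, (iii) follows.
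\end{proof}

Let $\gamma\in(1,d)$ and $\beta\in(0,1)$ be exponents given by Lemma \ref{l:tube} for $k=d$ and $k=1$ respectively. For $j\ge1$ let $r_j=2^{-j}$ and $\delta_j\in(0,1]$. Define
\[
\chi(r)=\max\Big\{\frac{4|r-r_j|}{r_j},\,\delta_j\Big\}^{\beta}\quad\text{if }|r-r_j|\le\frac{r_j}{4}\text{ for some }j,
\]
and $\chi(r)=1$ otherwise. Set
\[
g(r)=r^\gamma\chi(r).
\]
The function $g$ will be the size of $|x||Du|$, and the walls will lie at $r=r_j$. We write the points of $\Sn\subset\mathbb C\times\R^d$ as
\[
\omega=(e^{i\theta}\cos r,\ \xi\sin r),\qquad 0\le r\le\frac\pi2,\quad\xi\in\mathbb S^{d-1},
\]
and we consider the metric
\[
\fg=dr^2+\frac{\cos^2r}{g(r)^2}\,d\theta^2+r^2|d\xi|^2 .
\]

\begin{proposition}\label{p:sphere}
There is an almost smooth homeomorphism $\Psi$ of $\Sn$, locally Lipschitz in $\{r>0\}$ and with Lipschitz inverse, such that $|d\Psi|^2\simeq\fg$ a.e. and the curve $\Gamma=\Psi(\{r=0\})$ has measure zero in $\Sn$.
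\end{proposition}

\begin{proof}
Identify $\{r\le1\}$ with $Z/\mathbb Z$, for $k=d$, by $s=\theta/2\pi$ and $\zeta=r\xi$. Let $\Psi_0$ be $\Phi_0$ on this set and the identity elsewhere. It has all the required properties, except that $\fg$ is replaced by the metric $\fg_0$ that corresponds to $\chi\equiv1$.

Let $N_j$ be the integer part of $r_j^{-1-\gamma}$. In the zone $|r-r_j|\le r_j/4$ we use the coordinates $s=N_j\theta/2\pi\in\R/N_j\mathbb Z$ and $y=4(r-r_j)/r_j\in[-1,1]$. Then, uniformly in $j$,
\[
\fg_0\simeq r_j^2\big(ds^2+dy^2+|d\xi|^2\big),\qquad
\fg\simeq r_j^2\big(\max\{|y|,\delta_j\}^{-2\beta}ds^2+dy^2+|d\xi|^2\big).
\]
Let $\Psi_1$ act in this zone by applying the planar map $\Phi_{\delta_j}$ to $(s,y)$, and let it be the identity outside the zones. It moves the points of the $j$-th zone by $O(r_j)$, so it is a homeomorphism of $\Sn$. It is locally bi-Lipschitz in $\{r>0\}$, and $\Psi_1^*\fg_0\simeq\fg$ by \eqref{e:tube}.

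We take $\Psi=\Psi_0\circ\Psi_1$. It remains to check that $\Psi^{-1}$ is Lipschitz. The map $\Psi^{-1}-\Psi_0^{-1}$ is continuous and vanishes on $\Gamma$. Outside $\Gamma$ it is locally Lipschitz with bounded differential, because $\fg$ and $\fg_0$ dominate a multiple of the round metric. Hence it is Lipschitz, and so is $\Psi^{-1}$.
\end{proof}

\subsection*{STEP 2. An equation in two variables}

The first inequality in \eqref{range} is equivalent to $(n-1)(p-4)>2(p-2)$. We can therefore fix $\gamma$ so close to $d$, and $\beta$ so close to $1$, that
\begin{equation}\label{e:exponents}
\tau:=\beta(p-3)-1>0,\qquad(\gamma+1)\tau\ge2\beta(p-2).
\end{equation}
We choose $\delta_j=r_j^{2/\tau}$. Then $\chi\gtrsim r^{2\beta/\tau}$. Since $2\beta/\tau\le(\gamma+1)/(p-2)\le\gamma$, we get
\begin{equation}\label{e:chi}
\chi^{p-2}\gtrsim r^{\gamma+1},\qquad g\gtrsim r^{\gamma+2\beta/\tau}\gtrsim r^{2\gamma}.
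\end{equation}
The volume element of $\fg$ is $\fm\,dr\,d\theta\,d\xi$, and we set
\[
\fm=\frac{r^{d-1}\cos r}{g},\qquad W=g^{p-2}\,\fm,\qquad\mu=\gamma(p-1)+d.
\]
In the next proposition the variable $t$ stands for $\log|x|$.

\begin{proposition}\label{p:reduced}
There are $T>0$ and almost smooth functions $v,c_1,c_2,S$ of $(t,r)\in\R\times[0,\frac\pi2]$, all $T$-periodic in $t$, with the following properties. The function $v$ is Lipschitz, $v(t,0)=0$, and a.e.
\begin{gather}
1-v\simeq\cos r,\qquad v_r>0,\qquad|v_t|+|v_r|\lesssim g,\label{e:v}\\
c_1\simeq c_2\simeq W,\qquad S\simeq\frac{Wg^2}{\cos r}.\label{e:c}
\end{gather}
The flux $Q=c_2v_r$ is continuous and vanishes for $r=0$ and $r=\frac\pi2$. In the sense of distributions,
\begin{equation}\label{e:reduced}
(\partial_t+\kappa)(c_1v_t)+Q_r+S=0.
\end{equation}
\end{proposition}

\begin{proof}
For small $r$ we shall prescribe $v$, $c_1$ and $S$, and compute $Q$ from \eqref{e:reduced}. The main point is to show that $Q$ is positive.

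\emph{The profile in $t$.} Let $\varepsilon\in(0,\frac12)$, to be fixed below. The function $h_0(s)=1-\varepsilon+\cos s$ changes sign, so there is a smooth positive $2\pi$-periodic function $b_0$ with $\int_0^{2\pi}h_0/b_0=0$. Let $h(t)=h_0(2\pi t/T)$, and let $b(t)$ be a constant multiple of $b_0(2\pi t/T)$. Taking first $T$ and then the multiple large, we have
\begin{equation}\label{e:b}
|h'|\le\kappa\varepsilon,\qquad|b'|\le\kappa b,\qquad\int_0^T\frac{|h|}{b}\,dt\le1.
\end{equation}
Hence there is a smooth $T$-periodic function $f$ with $bf'=-h$ and $1\le f\le2$.

Let $j_0\ge2$ be an integer, also to be fixed below. For $j>j_0$ set $f_j(t)=f(t+jT/2)$ and $b_j(t)=b(t+jT/2)$, and let $f_{j_0}=b_{j_0}=1$. Since $h\ge-\varepsilon$ and $h(t)+h(t+T/2)=2(1-\varepsilon)$, the functions $E_j=-(\partial_t+\kappa)(b_jf_j')$ satisfy
\begin{equation}\label{e:E}
E_j\ge-2\kappa\varepsilon\quad(j\ge j_0),\qquad E_j+E_{j+1}\ge\kappa\quad(j>j_0).
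\end{equation}
Put $V_j=r_j^{2\gamma}f_j$. Since $\gamma>1$, we have $\frac12r_j^{2\gamma}\le V_j-V_{j+1}\le2r_j^{2\gamma}$.

\emph{The profile in $r$.} Let $R=\frac32r_{j_0}$. The intervals $I_j=[\frac34r_j,\frac32r_j]$, $j\ge j_0$, tile $(0,R]$. As $\beta(p-3)=1+\tau$,
\begin{equation}\label{e:resistance}
\int_{I_j}\chi^{3-p}\,dr\simeq r_j\delta_j^{-\tau}=r_j^{-1}.
\end{equation}
Let $\psi_j$ be the function that increases from $0$ to $1$ on $I_j$ with derivative proportional to $\chi^{3-p}$. By \eqref{e:resistance}, $\psi_j'\simeq r\chi^{3-p}$. In particular $\psi_j$ approaches a step at $r_j$: as $j\to\infty$,
\begin{equation}\label{e:step}
\psi_j(sr_j)\to0\quad\text{for }\tfrac34\le s<1,\qquad\psi_j(sr_j)\to1\quad\text{for }1<s\le\tfrac32 .
\end{equation}
We define
\[
v(t,r)=V_{j+1}(t)+\big(V_j(t)-V_{j+1}(t)\big)\psi_j(r)\qquad\text{for }r\in I_j,\ j\ge j_0,
\]
and $v(t,0)=0$. This function is continuous, $0\le v\le\frac12$, and $v(t,R)$ does not depend on $t$. By \eqref{e:chi},
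\begin{equation}\label{e:vr}
v_r\simeq r^{2\gamma+1}\chi^{3-p}=g\,r^{\gamma+1}\chi^{2-p}\lesssim g,\qquad|v_t|\lesssim r^{2\gamma}\lesssim g.
\end{equation}

\emph{The flux.} For $j\ge j_0$, on the channel $J_j=(r_j,2r_j)\cap(0,R)$ we set
\[
c_1=b_j(t)W,\qquad S=\varepsilon Wg^2.
\]
We define $Q$ on $\R\times[0,R]$ by \eqref{e:reduced} and $Q(t,0)=0$. Let $\omega_j=1-\psi_j$ on $J_j\cap I_j$ and $\omega_j=\psi_{j-1}$ on the rest of $J_j$. On these two parts, $v-V_j$ equals $(V_{j+1}-V_j)\omega_j$ and $(V_{j-1}-V_j)\omega_j$ respectively. Therefore
\begin{equation}\label{e:Qr}
Q_r=r_j^{2\gamma}\,W\,\big(E_j(t)+\mathcal R_j(t,r)\big)\quad\text{on }J_j,\qquad|\mathcal R_j|\le4^\gamma\varepsilon+C_\varepsilon\,\omega_j(r),
\end{equation}
where $C_\varepsilon$ does not depend on $j$ or $j_0$. By \eqref{e:step}, once $\varepsilon$ is given, we can take $j_0$ so large that
\[
C_\varepsilon\int_{J_j}\omega_j\,dr\le\varepsilon r_j\qquad\text{for all }j\ge j_0.
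\]
Recall that $\chi\le1$, with equality on $[\frac54r_j,\frac32r_j]$. So there are $c_0,C_0>0$, independent of $\varepsilon$ and $j_0$, such that
\[
r_j^{2\gamma}W\le C_0r_j^{\mu-1}\quad\text{on }J_j,\qquad r_j^{2\gamma}\int_{J_j}W\,dr\ge c_0r_j^\mu.
\]
It follows from \eqref{e:E} and \eqref{e:Qr} that the integral of $Q_r(t,\cdot)$ over any subinterval of $J_j$ is at least $-C_1\varepsilon r_j^\mu$, with $C_1$ independent of $\varepsilon$ and $j_0$. If $E_j(t)\ge\kappa/2$, the integral over all of $J_j$ is at least $(c_0\kappa/2-C_1\varepsilon)r_j^\mu$.

Now let $r\in\overline{J_j}$. By \eqref{e:E}, for each $t$ one of the numbers $E_{j+1}(t)$, $E_{j+2}(t)$ is at least $\kappa/2$. Summing over the channels, we find
\[
Q(t,r)\ge\frac{c_0\kappa}{2}\,r_{j+2}^\mu-C_1\varepsilon\sum_{i\ge j}r_i^\mu\ge\Big(\frac{c_0\kappa}{2\cdot4^{\mu}}-2C_1\varepsilon\Big)r_j^\mu.
\]
We fix $\varepsilon$ so that the last bracket is positive, and then we fix $j_0$. The bound $Q\lesssim r^\mu$ is clear from \eqref{e:Qr}. Thus
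\begin{equation}\label{e:Q}
Q\simeq r^\mu\qquad\text{for }0<r\le R.
\end{equation}
By \eqref{e:vr}, the function $c_2:=Q/v_r$ satisfies $c_2\simeq r^{\mu-2\gamma-1}\chi^{p-3}\simeq W$.

\emph{The outer region.} For $R\le r\le\frac\pi2$ we continue $v$ and $Q$ as affine functions of $r$, with $v=1$ and $Q=0$ at $r=\frac\pi2$. We put $c_1=W$, $c_2=Q/v_r$ and $S=-Q_r$. Here $v_t=0$, so \eqref{e:reduced} holds, and it holds across $r=R$ because $Q$ is continuous. In this region $g\simeq v_r\simeq S\simeq1$ and $1-v\simeq Q\simeq W\simeq\cos r$, which gives \eqref{e:v} and \eqref{e:c}.
\end{proof}

\subsection*{STEP 3. A solution with a matrix coefficient}

Let $\Lambda=e^T$. We define
\[
X(t,\omega)=e^t\Psi(\omega),\qquad U(t,\omega)=\big(1-v(t,r)\big)e^{i\theta},\qquad u=U\circ X^{-1}.
\]
By \eqref{e:v}, $U$ is Lipschitz on $\R\times\Sn$ with its standard metric. Since $\Psi^{-1}$ is Lipschitz, $u$ is locally Lipschitz in $\R^n\setminus\{0\}$. It satisfies $u(\Lambda x)=u(x)$, and it maps the unit sphere onto the closed unit disc.

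By Proposition \ref{p:sphere}, $|dX|^2\simeq e^{2t}(dt^2+\fg)$. In the metric $dt^2+\fg$, the squared norm of the differential of $U$ is
\[
v_t^2+v_r^2+\frac{g^2(1-v)^2}{\cos^2r}\simeq g^2.
\]
Regarding $r$ and $g$ as functions of $x$, we obtain
\begin{equation}\label{e:Du}
|Du|\simeq\frac{g}{|x|}\lesssim\frac1{|x|}\quad\text{a.e.}
\end{equation}
As $p<n$, it follows that $u\in W^{1,p}_{\rm loc}(\R^n;\R^2)$. Moreover $u$ is almost smooth, and $Du$ has rank two a.e., because $v_r>0$ and $v<1$ a.e.

\begin{proposition}\label{p:matrix}
There is an almost smooth field $\ba$ of symmetric matrices such that
\[
\ba\simeq|Du|^{p-2}I,\qquad\ba(\Lambda x)=\Lambda^{2-p}\ba(x),\qquad\Div(\ba Du^\alpha)=0\ \text{ in }\R^n,\quad\alpha=1,2.
\]
\end{proposition}

\begin{proof}
For maps $Y,\varphi$ with values in $\R^2$ consider the bilinear form
\begin{multline}\label{e:form}
\mathcal E(Y,\varphi)=\int e^{\kappa t}\Big(c_1\,Y_t\cdot\varphi_t+c_2\,Y_r\cdot\varphi_r\\
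+\frac{S}{1-v}\,Y_\theta\cdot\varphi_\theta+\frac{W}{r^2}\,\nabla_\xi Y\cdot\nabla_\xi\varphi\Big)\,dt\,dr\,d\theta\,d\xi.
\end{multline}
By \eqref{e:v} and \eqref{e:c}, for $Y=\varphi$ the bracket is comparable to $g^{p-2}\fm$ times the squared norm of $d\varphi$ in the metric $dt^2+\fg$. The change of variables $x=X(t,\omega)$ therefore turns $\mathcal E$ into $\sum_\alpha\int\ba DY^\alpha\cdot D\varphi^\alpha\,dx$, where $\ba$ is symmetric and almost smooth, and
\[
\ba\simeq e^{(\kappa+2-n)t}g^{p-2}I=\Big(\frac g{|x|}\Big)^{p-2}I.
\]
This and \eqref{e:Du} give the first assertion. The second follows from the periodicity in $t$.

Let $\varphi\in C_c^\infty(\R^n\setminus\{0\};\R^2)$ and $\eta\in C_c^\infty(0,\frac\pi2)$. The function
\[
\phi(t,r)=\int e^{i\theta}\cdot(\varphi\circ X)\,d\theta\,d\xi
\]
is bounded, and locally Lipschitz for $r>0$. Since $U_{\theta\theta}=-U$ and $\nabla_\xi U=0$, equation \eqref{e:reduced} gives
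\[
\mathcal E\big(U,\eta(r)\,\varphi\circ X\big)=\int e^{\kappa t}\big(-c_1v_t(\eta\phi)_t-Q(\eta\phi)_r+S\eta\phi\big)\,dt\,dr=0.
\]
In other words,
\[
\sum_\alpha\int\eta(r)\,\ba Du^\alpha\cdot D\varphi^\alpha\,dx=\int e^{\kappa t}\,Q\,\eta'\phi\,dt\,dr.
\]
We let $\eta$ increase to $1$, with $\int|\eta'|\,dr=2$ and with $\eta'$ concentrating at the end points. The right-hand side tends to zero, because $Q$ is continuous and vanishes there. The sets $\{r=0\}$ and $\{r=\frac\pi2\}$ have measure zero in $\R^n$. Hence $\Div(\ba Du^\alpha)=0$ in $\R^n\setminus\{0\}$.

Finally, $|\ba Du^\alpha|\lesssim|x|^{1-p}$. Cutting off a test function in a ball of radius $\rho$ about the origin thus produces an error $O(\rho^{n-p})$, and the equation holds in $\R^n$.
\end{proof}

\subsection*{STEP 4. Passage to a scalar coefficient and proof of Theorem \ref{t:main}}

We need a version of a standard lemma of convex integration, compare \cite[Chapter 3]{Kir}.

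\begin{lemma}\label{l:lam}
Let $V\subset\R^n$ be open and bounded, let $E=e\otimes e$ with $|e|=1$, let $t'<0<t''$ and $\epsilon>0$. There is an almost smooth $\psi\in C^{1,1}(\R^n)$, vanishing with its gradient outside $V$, such that $\dist(D^2\psi,\{t'E,t''E\})<\epsilon$ a.e. in $V$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the segment from $t'E$ to $t''E$. Let $\mathcal F$ be the set of all $\psi\in C_c^\infty(V)$ with $\sup\dist(D^2\psi,\Sigma)<\epsilon$. Suppose that $\psi\in\mathcal F$ and that $V'\subset V$ is open. For some $\epsilon'<\epsilon$ we can fill most of $V'$ with finitely many disjoint cubes, having one edge parallel to $e$, on each of which $|D^2\psi-tE|<\epsilon'$ for some $t\in(t',t'')$.

On such a cube we add to $\psi$ the function $N^{-2}\eta(y)F(Ne\cdot y)$. Here $0\le\eta\le1$ is a cut-off function equal to $1$ on most of the cube. The function $F$ is smooth and periodic, $t+F''\in[t',t'']$ everywhere, and $t+F''\in\{t',t''\}$ on two intervals that fill most of the period. The Hessian of the added term is $\eta F''E+O(1/N)$. For large $N$ we obtain a new element of $\mathcal F$, equal to $\psi$ outside a compact subset of $V'$. Its Hessian is at distance less than $\epsilon$ from $\{t'E,t''E\}$ on a finite union of closed boxes that fills at least half of $V'$.

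We start from $\psi=0$ and $V'=V$, and we repeat this operation, each time removing the boxes from $V'$. The resulting sequence is bounded in $C^{1,1}$ and is eventually constant on each box. The limit of a subsequence has the required properties.
\end{proof}

Let $\mathcal O\subset\R^n$ be open and bounded. We consider pairs $(u,\ba)$ in which $u:\overline{\mathcal O}\to\R^2$ is Lipschitz, $\ba$ is a bounded measurable field of symmetric matrices, and $\Div(\ba Du^\alpha)=0$ in $\mathcal O$ for $\alpha=1,2$. A point is \emph{regular} if, near it, $u$ is smooth, $Du$ has rank two, and $\ba$ is continuous and positive definite. A pair is regular if almost every point is regular. Two pairs $(u,\ba)$ and $(\tilde u,\tilde\ba)$ are \emph{equivalent} if $\tilde u=u$ on $\partial\mathcal O$ and
\[
\int_{\mathcal O}\tilde\ba D\tilde u^\alpha\cdot D\varphi\,dx=\int_{\mathcal O}\ba Du^\alpha\cdot D\varphi\,dx\qquad\text{for all Lipschitz }\varphi:\R^n\to\R.
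\]
We denote the eigenvalues of $\ba$ by $\lambda_1\le\dots\le\lambda_n$, and we put $\ell_k=\lambda_k/\lambda_n$.

\begin{proposition}\label{p:scalar}
Let $(u,\ba)$ be a regular pair with $\ell_1\ge\ell>0$ a.e. Then it is equivalent to a pair $(\tilde u,wI)$, with $w$ scalar, such that
\[
C^{-1}|Du|\le|D\tilde u|\le C|Du|,\qquad C^{-1}\lambda_n\le w\le C\lambda_n\qquad\text{a.e.},
\]
where $C$ depends only on $n$ and $\ell$.
\end{proposition}

\begin{proof}
\emph{A local modification.} We show how to raise the smallest eigenvalue to the level of the largest one. Fix a regular point $x_0$. Let $z=Du(x_0)$ and $\ba_0=\ba(x_0)$; in this paragraph the eigenvalues are those of $\ba_0$. Let $e$ be a unit eigenvector for $\lambda_1$, and set
\[
E=e\otimes e,\qquad\ba_0'=\ba_0-\lambda_1E,\qquad s=\sqrt{1-\ell_1}.
\]
With a right inverse $z^+$ of $z$, define
\[
H(x)=x-x_0+z^+\big(u(x)-u(x_0)-z(x-x_0)\big).
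\]
Then $DH(x_0)=I$ and $u=u(x_0)+zH$. Let $B$ be a small ball centred at $x_0$, and let $V=H(B)$. Define $\bb$ on $V$ by
\begin{equation}\label{e:push}
\bb\circ H=\frac{DH\,\ba\,DH^T}{\det DH}.
\end{equation}
The equation for $u^\alpha$ becomes $\Div(\bb z^\alpha)=0$ in $V$.

Let $\psi$ be given by Lemma \ref{l:lam}, with a small $\epsilon$, for the two values $t_\pm=(1\pm s)^{-1}-1$. If $s=0$, we take $\psi=0$. The map $Y(y)=y+D\psi(y)$ is the gradient of a uniformly convex $C^{1,1}$ function. It is thus a bi-Lipschitz homeomorphism of $\R^n$, and it is the identity outside $V$. We set
\begin{gather*}
\tilde H=Y^{-1}\circ H,\qquad\tilde u=u(x_0)+z\tilde H,\\
\tilde\bb=\bb+\frac2{\lambda_1}\Big(\operatorname{tr}(\ba_0D^2\psi)\,\ba_0-\ba_0\,D^2\psi\,\ba_0\Big),
\end{gather*}
and we define $\tilde\ba$ in $B$ by requiring \eqref{e:push} for $\tilde H,\tilde\ba,\tilde\bb$. The field $\tilde\bb-\bb$, extended by zero, is symmetric and divergence free in $\R^n$. Moreover $\tilde H=H$ on $\partial B$. Hence, for every Lipschitz $\varphi$,
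\begin{align*}
\int_B\tilde\ba D\tilde u^\alpha\cdot D\varphi
&=\int_V\tilde\bb z^\alpha\cdot D(\varphi\circ\tilde H^{-1})=\int_V\bb z^\alpha\cdot D(\varphi\circ\tilde H^{-1})\\
&=\int_V\bb z^\alpha\cdot D(\varphi\circ H^{-1})=\int_B\ba Du^\alpha\cdot D\varphi.
\end{align*}
So the two pairs are equivalent in $B$.

Let $o(1)$ denote terms that tend to zero uniformly as $\epsilon$ and the radius of $B$ tend to zero. At almost every point of $B$, for one choice of the sign,
\[
D\tilde H=I\pm sE+o(1),\qquad\tilde\bb\circ\tilde H=\lambda_1E+(1+2t_\pm)\ba_0'+o(1).
\]
Since $1+2t_\pm=(1\mp s)/(1\pm s)$ and $\lambda_1=(1-s^2)\lambda_n$, we conclude that
\begin{equation}\label{e:new}
D\tilde u=z(I\pm sE)+o(1),\qquad\tilde\ba=(1\mp s)\big(\lambda_nE+\ba_0'\big)+o(1).
\end{equation}
In particular the new pair is regular in $B$. The eigenvalues of $\lambda_nE+\ba_0'$ are $\lambda_2,\dots,\lambda_n,\lambda_n$.

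\emph{Iteration.} Let $\eta>0$. By \eqref{e:new}, and by the continuity of $Du$ and $\ba$ at $x_0$, in every sufficiently small ball about $x_0$ we can arrange that, at almost every point,
\begin{equation}\label{e:sweep}
\begin{gathered}
\tilde\ell_k\ge\ell_{k+1}-\eta\quad(1\le k<n),\\
|D\tilde u-Du|\le\big(\sqrt{1-\ell_1}+\eta\big)|Du|,\qquad|\tilde\lambda_n-\lambda_n|\le\big(\sqrt{1-\ell_1}+\eta\big)\lambda_n.
\end{gathered}
\end{equation}
By Vitali's theorem, countably many disjoint balls of this kind cover almost all of $\mathcal O$. We modify the pair in all of them. The changes of $u$ vanish on the boundaries of the balls and have uniformly bounded gradients, so the new map is Lipschitz. We obtain a regular pair, equivalent to $(u,\ba)$ in $\mathcal O$, that satisfies \eqref{e:sweep} a.e.

We repeat this operation with the tolerances $\eta_i=4^{-i}\eta_0$, $i\ge0$. This gives a sequence of equivalent pairs $(u_i,\ba_i)$, starting from $(u,\ba)$. The first line of \eqref{e:sweep} and the identity $\ell_n=1$ give
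\[
\ell_1^{(i)}\ge\ell-2\eta_0\quad(i\ge0),\qquad\ell_1^{(i)}\ge1-(\eta_{i-1}+\dots+\eta_{i-n+1})\quad(i\ge n-1).
\]
We fix $\eta_0$ small in terms of $\ell$. Then $(1-\ell_1^{(i)})^{1/2}+\eta_i\le\vartheta_i$ a.e., where the numbers $\vartheta_i<1$ are summable and depend only on $n$ and $\ell$. By the second line of \eqref{e:sweep}, the ratios $|Du_i|/|Du|$ and $\lambda_n^{(i)}/\lambda_n$ stay between $\prod(1-\vartheta_i)>0$ and $\prod(1+\vartheta_i)<\infty$. It also follows that $Du_i$ and $\lambda_n^{(i)}$ converge in $L^\infty$. Let $\tilde u=\lim u_i$ and $w=\lim\lambda_n^{(i)}$. Since $\ell_1^{(i)}\to1$ uniformly, $\ba_i\to wI$ in $L^\infty$. Equivalence passes to the limit.
\end{proof}

We can now prove Theorem \ref{t:main}. The pair $(u,\ba)$ of Step 3 is regular in the annulus $\mathcal O=\{1<|x|<\Lambda\}$, and $\ell_1\simeq1$. Let $(\tilde u,wI)$ be given by Proposition \ref{p:scalar}. We extend it to $\R^n\setminus\{0\}$ by
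\[
\tilde u(\Lambda x)=\tilde u(x),\qquad w(\Lambda x)=\Lambda^{2-p}w(x).
\]
The map $\tilde u$ coincides with $u$ on the spheres $|x|=\Lambda^k$, $k\in\mathbb Z$. So it is bounded, it is locally Lipschitz outside the origin, and it maps the unit sphere onto the closed unit disc. By \eqref{e:Du} it belongs to $W^{1,p}_{\rm loc}(\R^n;\R^2)$.

The two pairs are equivalent in each annulus $\Lambda^k\mathcal O$, and $|x|^{1-p}$ is locally integrable. Summing over $k$, we get for all $\varphi\in C_c^\infty(\R^n)$
\[
\int w\,D\tilde u^\alpha\cdot D\varphi\,dx=\int\ba Du^\alpha\cdot D\varphi\,dx=0.
\]
Finally, $w\simeq|Du|^{p-2}\simeq|D\tilde u|^{p-2}$, and these functions are positive a.e. Thus $\tilde u$ solves \eqref{system} with $a=w|D\tilde u|^{2-p}\simeq1$. Multiplying $a$ by a constant, and changing it on a null set, we obtain \eqref{coeff}. \qed

\section{Examples}\label{s:examples}

\subsection*{Example 1}

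A weak solution of \eqref{system} belongs to $W^{1,s}_{\rm loc}$ for some $s>p$. Hence, for $p<n$, the set of its non-Lebesgue points has Hausdorff dimension strictly less than $n-p$, see \cite{Giusti}. For large $p$, every integer dimension allowed by this bound occurs.

Let $p>\frac{16}3$ and let $k$ be an integer with $0\le k<n-p$. Then Theorem \ref{t:main} applies in dimension $n-k$. We regard $u$ and $a$ as functions on $\R^{n-k}\times\R^k$ that do not depend on the last $k$ variables. By Fubini's theorem, $u$ is still a weak solution. By the dilation invariance, its mean oscillation does not tend to zero at any point of $\{0\}\times\R^k$.

\begin{corollary}
Let $\frac{16}3<p<n$ and $m\ge2$. There is a system \eqref{system}--\eqref{coeff} with a weak solution that has no Lebesgue point on a $k$-dimensional plane if and only if $k<n-p$.
\end{corollary}

\subsection*{Example 2}

We turn to nondegenerate integrands such as \eqref{nondeg}. Let $F\in C^1([0,\infty))$ be convex, with
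\begin{equation}\label{e:F}
F'(s)\simeq(1+s)^{p-2}s.
\end{equation}
We assume \eqref{range} and keep all the objects of Steps 1 and 2. The natural weight is now
\[
\hat W=(g+e^t)^{p-2}\fm.
\]
For $t<t_0$, with $t_0$ very negative, we shall find a solution $\hat v,\hat c_1,\hat c_2,\hat S$ of \eqref{e:reduced} that satisfies \eqref{e:c} with $\hat W$ in place of $W$, and \eqref{e:v} with $g+e^t$ in place of $g$.

Define $\rho=\rho(t)$ by $\rho^{\gamma+2\beta/\tau}=e^t$. We may assume that $\rho<R$. By \eqref{e:chi}, $\hat W\simeq W$ for $r\ge\rho/2$. So the main change is needed in the core $r\le\rho$. Since $\beta<1$, we have $\int_{I_j}\chi^{-1}dr\lesssim r_j$. Together with $\gamma<d$, this gives for $r\le R$
\[
N(t,r):=\int_0^r\hat W\,dr\simeq(r^\gamma+e^t)^{p-2}r^{d-\gamma}.
\]
In the core, the radial derivative of $\hat v$ will be comparable to
\[
P:=\frac{\rho^{2\gamma}N}{\hat W}\simeq\rho^{2\gamma}\,r\chi\,\Big(\frac{r^\gamma+e^t}{r^\gamma\chi+e^t}\Big)^{p-2}.
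\]
For $\rho/2\le r\le\rho$ we have $P\simeq v_r$, by \eqref{e:vr}. For $r\le\rho$ we have
\[
P\lesssim\rho^{2\gamma}\,r\,\max\{\chi,\rho^{2\beta/\tau}\}^{3-p}.
\]
As in \eqref{e:resistance}, the integral of the right-hand side over $I_j$ is $O(\rho^{2\gamma-2}r_j^2)$. Using also \eqref{e:exponents}, we get
\begin{equation}\label{e:P}
\int_0^\rho P\,dr\lesssim\rho^{2\gamma},\qquad P\lesssim e^t\rho^{\gamma+1-2\beta(p-2)/\tau}\le e^t\quad\text{for }r\le\rho.
\end{equation}

Let $\eta=\eta_*(r/\rho(t))$, where $\eta_*$ is smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The function $G=1+\eta(\hat W/W-1)$ satisfies $GW\simeq\hat W$ and $0\le G_t\lesssim G$. For $r\le R$ and a large constant $C_*$, we put
\[
\hat v=v+\int_0^r\eta\,(P-v_r)\,dr-C_*\rho^{2\gamma},\qquad\hat c_1=Gc_1,\qquad\hat S=GS.
\]
We define $\hat Q$ by \eqref{e:reduced} and $\hat Q(t,0)=0$. There are three contributions to $\hat Q_r-Q_r$.

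First, the factor $G$ changes the terms containing $v$ and $S$ only where $r\le\rho$, and there they are $O(\rho^{2\gamma}\hat W)$. Second, the first two $t$-derivatives of $\eta$, $P$ and $v_r$ are $O(1)$, $O(P)$ and $O(v_r)$ respectively. By \eqref{e:P}, the integral in $\hat v$ and its first two $t$-derivatives are therefore $O(\rho^{2\gamma})$, so the integral contributes $O(\rho^{2\gamma}\hat W)$. Third, writing $\rho^{2\gamma}=e^{\sigma t}$ with $\sigma>0$, the last term of $\hat v$ contributes on $J_j$
\[
C_*\sigma\rho^{2\gamma}\,GWb_j\Big(\sigma+\kappa+\frac{b_j'}{b_j}+\frac{G_t}{G}\Big)\simeq C_*\rho^{2\gamma}\hat W,
\]
by \eqref{e:b}. We fix $C_*$ so large that the third contribution dominates. Then
\[
\hat Q\simeq Q+\rho^{2\gamma}N.
\]

By \eqref{e:Q}, for $r\le\rho$ we have $\hat Q\simeq P\hat W$ and $\hat v_r\simeq P$. For $\rho\le r\le R$ we have $\hat Q\simeq Q$ and $\hat v_r=v_r$. In both cases $\hat c_2:=\hat Q/\hat v_r\simeq\hat W$, and $0<\hat v_r\lesssim g+e^t$. Also $|\hat v_t|\lesssim r^{2\gamma}+\rho^{2\gamma}\lesssim g+e^t$.

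For $r\ge R$ we continue $\hat v$ and $\hat Q$ affinely, as in Step 2. We put $\hat c_1=W$ and $\hat c_2=\hat Q/\hat v_r$, and we define $\hat S$ by \eqref{e:reduced}. Then $\hat S=-\hat Q_r+O(\rho^{2\gamma})\simeq1$, and $1-\hat v\simeq\cos r$ for all $r$, provided $t_0$ is negative enough.

The argument of Step 3 now gives, in a ball about the origin, a bounded $W^{1,p}$ solution of $\Div(\ba Du^\alpha)=0$ with $g\lesssim|x||Du|\lesssim g+|x|$. Hence
\[
\ba\simeq\Big(1+\frac g{|x|}\Big)^{p-2}I\simeq(1+|Du|)^{p-2}I.
\]
Since $\hat v(t,0)<0$, the image of every small sphere about the origin contains the unit disc. We apply Proposition \ref{p:scalar} in each annulus $\Lambda^k\mathcal O$ contained in the ball. This gives a bounded discontinuous solution of $\Div(wD\tilde u^\alpha)=0$ with $w\simeq(1+|D\tilde u|)^{p-2}$. By \eqref{e:F}, $a:=w|D\tilde u|/F'(|D\tilde u|)\simeq1$. By convexity we have proved the following.

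\begin{corollary}\label{c:nondeg}
Let $n\ge6$ and assume \eqref{range}. Let $F\in C^1([0,\infty))$ be convex and satisfy \eqref{e:F}. There are a ball $B\subset\R^n$ and a coefficient $a$ satisfying \eqref{coeff} such that $\int_B a(x)F(|Du|)\,dx$ has a bounded local minimizer $u\in W^{1,p}(B;\R^2)$ with no continuous representative.
\end{corollary}

\subsection*{Example 3}

We consider the integral \eqref{aniso}. Up to the factor $p$, its Euler system is given by $A^\alpha(x,z)=\sum_i|ze_i|^{p-2}(z^\alpha\cdot e_i)\,e_i$. The indicator function is $\sum_i|ze_i|^{p-2}(ze_i\cdot u)^2/|u|^2$, and $A^\alpha\cdot z^\alpha\ge\sum_i|z^\alpha\cdot e_i|^p$. Thus \eqref{meier} and \eqref{cc} hold. Here the conductivity in the direction $e_i$ is small as soon as $Du\,e_i$ is small, so no walls are needed.

Let $n\ge5$ and $2+\frac2{n-3}<p<n$. We use Proposition \ref{p:sphere} with $\delta_j=1$, so that $g=r^\gamma$. We take $\gamma$ so close to $d$ that $(\gamma-1)(p-2)>2$. With $\fm$, $W$ and $\mu$ defined as in Step 2, let
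\[
\mu'=\mu+(\gamma-1)(p-2)-2>\mu,\qquad c=\frac{\kappa}{2\mu},\qquad\mathcal D=\partial_t-c\,r\,\partial_r.
\]
The field $\mathcal D$ produces a drift towards $\Gamma$. A similar coupling of radial and tangential derivatives is used by Guerra \cite{Gue} for linear equations. For $r\le R$ we set
\[
v=r^{2\gamma},\qquad A=\frac{r^{\mu-1-2\gamma}}{2\gamma c}\simeq W,\qquad S=\frac\kappa2\,r^{\mu-1}-\mu'r^{\mu'-1},\qquad Q=cr^\mu+r^{\mu'},
\]
where $R<\frac12$ is so small that $S\simeq r^{\mu-1}$. For $r\ge R$ we define $v,Q,c_1,c_2,S$ as in the outer region of Step 2. Let $U=(1-v)e^{i\theta}$ and $u=U\circ X^{-1}$. As in Step 3, $u$ is bounded and belongs to $W^{1,p}_{\rm loc}(\R^n;\R^2)$. It is homogeneous of degree zero and not constant.

We keep the form \eqref{e:form} for $r>R$. For $r<R$ we replace its bracket by
\begin{equation}\label{e:form2}
A\,\mathcal DY\cdot\mathcal D\varphi+\frac{S}{1-v}\,Y_\theta\cdot\varphi_\theta+\frac{r^{\mu'}}{v_r}\,Y_r\cdot\varphi_r.
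\end{equation}
In this region $A\,\mathcal DU=r^{\mu-1}e^{i\theta}$. So, for $Y=U$, integration of \eqref{e:form2} in $\theta$ and $\xi$ gives $r^{\mu-1}\phi_t-Q\phi_r+S\phi$. We have $-\kappa r^{\mu-1}+Q_r+S=0$, and $Q$ is continuous on $[0,\frac\pi2]$ and vanishes at the end points. The proof of Proposition \ref{p:matrix} then shows that
\begin{equation}\label{e:EL}
\mathcal E(U,\varphi\circ X)=0\qquad\text{for all }\varphi\in C_c^\infty(\R^n;\R^2).
\end{equation}

It remains to recognize \eqref{e:EL} as the Euler system of an integral \eqref{aniso}. For $r<R$ let
\[
Z_{1,2}=\mathcal D\pm\Big(\frac{S}{(1-v)A}\Big)^{1/2}\partial_\theta,\qquad Z_3=\partial_r.
\]
The coefficient of $\partial_\theta$ is comparable to $g$, so $|Z_1U|\simeq|Z_2U|\simeq g$. The first two terms of \eqref{e:form2} add up to $\frac A2\sum_{i=1}^2Z_iY\cdot Z_i\varphi$, and $A\simeq\fm|Z_iU|^{p-2}$ for $i=1,2$. Since $\mu'=d-1-\gamma+(2\gamma-1)(p-1)$, we also have $r^{\mu'}/v_r\simeq\fm|Z_3U|^{p-2}$.

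For $r>R$ let $Z_1=\partial_t$, $Z_2=(\cos r)^{-1}\partial_\theta$ and $Z_3=\partial_r$. There $Z_1U=0$ and $|Z_2U|\simeq|Z_3U|\simeq1$. In both regions let $Z_4,\dots,Z_n$ be a measurable $\fg$-orthonormal frame tangent to the spheres of the variable $\xi$. These fields annihilate $U$.

The frame $Z_1,\dots,Z_n$ is uniformly equivalent to an orthonormal frame of $dt^2+\fg$. By the above, there are measurable functions $k_i\simeq1$ such that
\[
\mathcal E(U,\varphi)=\int e^{\kappa t}\,\fm\sum_{i=1}^nk_i\,|Z_iU|^{p-2}\,Z_iU\cdot Z_i\varphi\;dt\,dr\,d\theta\,d\xi.
\]
Under the map $X$ we have $dx\simeq e^{nt}\fm\,dt\,dr\,d\theta\,d\xi$, and the vectors $e^{-t}dX(Z_i)$ form a bounded matrix with bounded inverse. Since $\kappa=n-p$, we can multiply these vectors by factors comparable to $1$ to obtain fields $e_i(x)$ for which \eqref{e:EL} is the Euler system of \eqref{aniso}. By convexity, $u$ is a local minimizer.

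\begin{corollary}\label{c:aniso}
Let $n\ge5$ and $2+\frac{2}{n-3}<p<n$. There is an integral of the form \eqref{aniso} with a bounded nonconstant local minimizer $u\in W^{1,p}_{\rm loc}(\R^n;\R^2)$ that is homogeneous of degree zero. In particular, $u$ is discontinuous at the origin.
\end{corollary}

\end{document}
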